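\documentclass[a4paper, 11pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{ques}{Question}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{quess}[thm]{Question}

\numberwithin{equation}{section}
\let\phi\varphi
\newcommand{\K}{\mathsf{k}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[A Kirchberg embedding theorem for $L_\K(1,2)$]{A Kirchberg embedding theorem for the Leavitt algebra $L_\K(1,2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
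Kirchberg proved that a separable unital $C^*$-algebra is nuclear if and only if it embeds into the Cuntz algebra $\mathcal O_2$ as the range of a conditional expectation. We prove the algebraic counterpart over an arbitrary field $\K$: a nonzero finitely generated $\K$-algebra is quasi-free, that is, has Hochschild dimension at most one, if and only if it embeds into the Leavitt algebra $L_\K(1,2)$ as the range of a conditional expectation. Hence the subalgebras of $L_\K(1,2)$ are exactly the subalgebras of finitely generated quasi-free algebras. Along the way we show that finitely generated quasi-free algebras are finitely presented. In the last section we prove that their embeddings into $L_\K(1,2)$ are unique up to polynomial homotopy, and that their embeddings into any central purely infinite simple algebra are classified up to homotopy by a bivariant Grothendieck group.
\end{abstract}

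\maketitle

\section{Introduction}

Throughout, $\K$ is an arbitrary field. Algebras are associative unital $\K$-algebras, and homomorphisms and embeddings preserve the unit unless we say otherwise. The Leavitt algebra
\[
L=L_\K(1,2)=\K\langle x_1,x_2,x_1^*,x_2^*\rangle\big/\big\langle x_i^*x_j=\delta_{ij},\ x_1x_1^*+x_2x_2^*=1\big\rangle
\]
is the first member of Leavitt's family $L_\K(m,n)$ of universal algebras whose free modules of ranks $m$ and $n$ are isomorphic \cite{Leavitt}. For $\K=\mathbb C$ it is a dense subalgebra of the Cuntz algebra $\mathcal O_2$.

The Kirchberg--Phillips classification rests on three facts about $\mathcal O_2$ (see \cite{KP} and \cite[Section 6.3]{Rordam}). A separable unital $C^*$-algebra embeds into $\mathcal O_2$ if and only if it is exact, or equivalently a subalgebra of a nuclear $C^*$-algebra. It is nuclear if and only if it embeds into $\mathcal O_2$ as the range of a conditional expectation. Finally, unital embeddings into $\mathcal O_2$ are unique up to approximate unitary equivalence.

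The search for algebraic versions began with Brownlowe and S\o rensen, who embedded the Leavitt path algebras of countable graphs into $L$ and asked whether some algebra of countable dimension fails to embed \cite[Theorem 4.1 and Question 4.7]{BS}. Corti\~nas and Montero proved that the embedding of a simple Leavitt path algebra of a finite graph is unique up to polynomial homotopy \cite[Theorem 1.3]{CM}. Bilich, Hazrat and Nam \cite{BHN} showed that the Weyl algebra does not embed into $L$ in characteristic zero. They also observed that the Bergman algebra of every finitely generated conical monoid admits a homomorphism into $L$, and they were led to the following general problem.

\begin{ques}[{\cite[Section 1]{BHN}}]
Which $\K$-algebras embed into $L_\K(1,2)$?
\end{ques}

The positive results just quoted start from a graph or a monoid, which provides a presentation of a special form. Kirchberg's theorem starts from an intrinsic property. In this article we show that the property which replaces nuclearity is \emph{quasi-freeness} in the sense of Cuntz and Quillen \cite{CQ}, also known as formal smoothness. By a conditional expectation onto a subalgebra $A$ we mean an $A$-bimodule retraction onto $A$.

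\begin{mainthm}
A nonzero finitely generated $\K$-algebra is quasi-free if and only if it embeds into $L_\K(1,2)$ as the range of a conditional expectation. In that case any two of its embeddings into $L_\K(1,2)$ are polynomially homotopic.
\end{mainthm}

The two assertions are Theorems \ref{main} and \ref{unique}. It follows that a nonzero algebra embeds into $L$ precisely when it is a subalgebra of a finitely generated quasi-free algebra (Corollary \ref{subalgebras}). The theorem applies to all the Bergman algebras above and to all $L_\K(m,n)$, but also to algebras with no underlying graph or monoid, such as universal localizations of free products of coordinate rings of smooth curves. Quasi-free algebras are hereditary, and the hypothesis cannot be weakened to heredity, because the Weyl algebra is hereditary in characteristic zero.

Our results also give information on quasi-free algebras themselves. Every finitely generated one is finitely presented (Proposition \ref{fp}). It has solvable word problem when $\K$ is computable, and it acts faithfully by bounded operators on a Hilbert space when $\K=\mathbb C$ (Corollary \ref{consequences}).

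Since no presentation is given, we cannot define a homomorphism by matching relations. Instead we deform a free module until it acquires a submodule of finite codimension over $L$. The deformation comes from Proposition \ref{key}, which plays the role of Voiculescu's absorption theorem \cite{Voiculescu}. The same proposition classifies embeddings into any central purely infinite simple algebra up to homotopy (Theorem \ref{group}), and gives a homotopy version of the Kirchberg--Phillips theorem for quasi-free algebras (Corollary \ref{KPcor}).

We use freely the following standard facts \cite{lpabook}: $L$ is hereditary and purely infinite simple, its centre is $\K$, and every nonzero finitely generated projective $L$-module is isomorphic to $L$. In particular $\M_r(L)\cong L$ for all $r\ge1$. Unadorned tensor products are over $\K$.

\section{Deforming representations of quasi-free algebras}

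In this section we show that a finitely generated quasi-free algebra is finitely presented (Proposition \ref{fp}), and deduce two ways of deforming its representations (Lemma \ref{perturb} and Proposition \ref{key}). We first recall the definition.

Let $A$ be an algebra. We regard $A\otimes A$ as a bimodule by $a(b\otimes b')a'=ab\otimes b'a'$, and let $\Omega_A$ be the kernel of the multiplication $\mu\colon A\otimes A\to A$. The map
\[
\dd\colon A\longrightarrow\Omega_A,\qquad \dd a=a\otimes1-1\otimes a,
\]
is the universal derivation: every derivation from $A$ to a bimodule is uniquely the composite of $\dd$ with a bimodule map. For an element $\xi$ of a bimodule we put $(b\otimes b')\#\xi=b\xi b'$, and extend this linearly to $A\otimes A$.

\begin{defn}[{\cite[Section 3]{CQ}, see also \cite{Schelter}}]
An algebra $A$ is \emph{quasi-free} if $\Omega_A$ is a projective bimodule. Equivalently, whenever $J$ is an ideal of an algebra $C$ with $J^2=0$, every homomorphism $A\to C/J$ lifts to $C$.
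\end{defn}

\begin{exam}\label{examples}
Free algebras, path algebras of finite graphs, coordinate rings of smooth affine curves and, in characteristic zero, group algebras of finitely generated virtually free groups are quasi-free. The class is closed under free products and universal localizations (see \cite{CQ,LeBruyn}).

Modulo an ideal of square zero, idempotent matrices lift, maps between finitely generated projective modules lift, and any lift of an isomorphism is an isomorphism. Hence Bergman's constructions \cite{Bergman} of universal idempotents and universal isomorphisms preserve quasi-freeness. So the algebras which he attaches to finitely generated conical monoids with order-unit are finitely generated and quasi-free. Among them are $L_\K(m,n)$ and the Leavitt path algebras of finite graphs, and in particular $L$.
\end{exam}

Until the end of Section 3, $A$ is a nonzero quasi-free algebra with generators $a_1,\dots,a_s$. We write $A=R/I$, where $R=\K\langle z_1,\dots,z_s\rangle$ and $z_i$ maps to $a_i$. Let $F_n$ be the span of the words of length at most $n$ in the $a_i$, with $F_n=0$ for $n<0$.

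\begin{lem}\label{fox}
There are derivations $\partial_1,\dots,\partial_s\colon A\to A\otimes A$ such that
\begin{equation}\label{chain}
D(a)=\sum_{i=1}^s\partial_i(a)\#D(a_i)\qquad(a\in A)
\end{equation}
for every derivation $D$ from $A$ to a bimodule.
\end{lem}

\begin{proof}
The bimodule map $(A\otimes A)^s\to\Omega_A$, $(w_i)\mapsto\sum_iw_i\#\dd a_i$, is onto, so it has a bimodule section. Let $(\partial_1,\dots,\partial_s)$ be the composite of $\dd$ with this section. Then \eqref{chain} holds for $D=\dd$, and hence for every $D$ by universality.
\end{proof}

For \emph{any} tuple $\xi=(\xi_1,\dots,\xi_s)$ of elements of a bimodule, the formula
\[
D_\xi(a)=\sum_{i=1}^s\partial_i(a)\#\xi_i
\]
defines a derivation. We fix an integer $c\ge1$ with $\partial_i(a_j)\in F_c\otimes F_c$ for all $i,j$, and we put
\[
\ell=4c+2.
\]
By the Leibniz rule,
\begin{equation}\label{degree}
\partial_i(F_n)\subseteq\sum_{p+q=n-1,\ p,q\ge0}F_{p+c}\otimes F_{q+c}.
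\end{equation}
Thus the $\partial_i$ cut an element into two pieces whose lengths add up correctly, up to a bounded error. They will serve as a linear substitute for the bounded cuts in the Cayley graph of a virtually free group (cf.\ \cite{MS}).

\begin{prop}\label{fp}
The ideal $I$ is generated by its elements of degree at most $2c$. In particular, every finitely generated quasi-free algebra is finitely presented.
\end{prop}

\begin{proof}
Let $A'$ be the quotient of $R$ by the ideal generated by these elements. Write $\bar r$ for the image of $r\in R$ in $A'$, and $F'_n$ for the length filtration of $A'$. The natural map $\epsilon\colon A'\to A$ is injective on $F'_{2c}$. Define derivations $\partial'_i\colon R\to A'\otimes A'$ by letting $\partial'_i(z_j)$ be the lift of $\partial_i(a_j)$ to $F'_c\otimes F'_c$. They satisfy the analogue of \eqref{degree}, and $(\epsilon\otimes\epsilon)\partial_i'(r)=\partial_i(\epsilon\bar r)$. Moreover,
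\begin{equation}\label{lifted}
\bar r\otimes1-1\otimes\bar r=\sum_i\partial'_i(r)\#(\bar z_i\otimes1-1\otimes\bar z_i)\qquad(r\in R).
\end{equation}
Indeed, both sides are derivations in $r$. For $r=z_j$ they lie in $F'_{2c}\otimes F'_{2c}$ and have the same image in $A\otimes A$, by \eqref{chain}.

Choose a linear projection $P$ of $A'$ onto $F'_{2c}$ which vanishes on $\ker\epsilon$. The linear maps $\xi_i(b)=\bar z_iP(b)-P(\bar z_ib)$ vanish on $\ker\epsilon$ and on $F'_{2c-1}$.

Assume that $\epsilon$ is injective on $F'_{n-1}$, and let $r\in I$ have degree at most $n$. Applying $b\otimes b'\mapsto bP(b')$ to \eqref{lifted} gives
\[
\bar r=\mu(w),\qquad\text{where } w=\sum_i(1\otimes\xi_i)\partial'_i(r).
\]
In \eqref{degree}, only the terms with $q\ge c$ survive $1\otimes\xi_i$. Hence $w\in F'_{n-1}\otimes A'$. Since $\xi_i$ factors through $\epsilon$ and $(\epsilon\otimes\epsilon)\partial_i'(r)=0$, we also have $(\epsilon\otimes1)w=0$. So $w=0$ and $\bar r=0$. By induction, $\epsilon$ is injective.
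\end{proof}

Two homomorphisms $A\to C$ are \emph{elementarily homotopic} if they are the values at $t=0$ and $t=1$ of a homomorphism $A\to C[t]$. \emph{Polynomial homotopy}, written $\simeq$, is the equivalence relation which this generates. The next lemma says that certain first order deformations are already homomorphisms.

\begin{lem}\label{perturb}
Let $\rho\colon A\to C$ be a homomorphism, and regard $C$ as an $A$-bimodule through $\rho$. Suppose that $\xi_1,\dots,\xi_s\in C$ satisfy $\xi_i\,\rho(F_{4c})\,\xi_j=0$ for all $i,j$. Then $a_j\mapsto\rho(a_j)-tD_\xi(a_j)$ defines a homomorphism $A\to C[t]$.
\end{lem}

\begin{proof}
Each $D_\xi(a_j)$ lies in $\sum_i\rho(F_c)\xi_i\rho(F_c)$. Therefore $D_\xi(a_i)\rho(F_{2c})D_\xi(a_j)=0$. If we substitute $\rho(a_j)-tD_\xi(a_j)$ for $z_j$ in a polynomial of degree at most $2c$, all terms divisible by $t^2$ thus vanish. By the Leibniz rule the result is $\rho(a)-tD_\xi(a)$, where $a$ is the image of the polynomial in $A$. So the relations of degree at most $2c$ are satisfied, and Proposition \ref{fp} applies.
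\end{proof}

Consequently, a module which is a compression of another one on $F_\ell$ becomes a submodule after a homotopy. We write simply $a$ for the operator by which $a\in A$ acts on a given left module.

\begin{prop}\label{key}
Let $B$ be an algebra and let $X$, $Y$ be $A$-$B$-bimodules. Suppose that $f\colon X\to Y$ and $g\colon Y\to X$ are $B$-linear maps with
\[
gaf=a\qquad\text{for all } a\in F_\ell.
\]
Then the action of $A$ on $Y$ is elementarily homotopic to an action $\rho'\colon A\to\End_B(Y)$ such that $\rho'(a)f=fa$ for all $a\in A$. Moreover, $\rho'(a_j)y=a_jy$ for all $j$ whenever $g(F_cy)=0$.
\end{prop}

\begin{proof}
The map $\kappa(a)=af-fa$ is a derivation $A\to\Hom_B(X,Y)$. Put $\xi_i=\kappa(a_i)g\in\End_B(Y)$. For $b\in F_{4c}$ we have $gb\kappa(a_j)=ba_j-ba_j=0$, so $\xi_ib\xi_j=0$. By Lemma \ref{perturb}, $\rho'(a_j)=a_j-D_\xi(a_j)$ defines an action which is elementarily homotopic to the given one. For $b\in F_c$ we have $\xi_ibf=\kappa(a_i)b$. Hence \eqref{chain} gives
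\[
D_\xi(a_j)f=\sum_i\partial_i(a_j)\#\kappa(a_i)=\kappa(a_j),
\]
that is, $\rho'(a_j)f=fa_j$. Finally, $g(F_cy)=0$ implies $D_\xi(a_j)y=0$.
\end{proof}

\section{Unital homomorphisms into $L_\K(1,2)$}

In this section we construct homomorphisms $A\to L$ which are injective on a prescribed finite-dimensional subspace (Theorem \ref{exist}). The first step is to show that, up to operators of finite rank, the part of $A$ beyond length $n$ is a direct summand of a free module, by a map which shortens words.

\begin{lem}\label{tail}
Let $n\ge 0$, let $P$ be a linear projection of $A$ onto $F_n$, and put $U=F_{n+1}$. Let $A$ act on $A\otimes U$ through the first factor. There are linear maps $\nabla\colon A\to A\otimes U$ and $\nu\colon A\otimes U\to A$ such that, with $e=\nabla\nu$, the following hold:
\begin{enumerate}[\upshape(1)]
\item $\nu\nabla=1-P$, $\nabla P=0$ and $P\nu=0$; hence $e^2=e$, $e\nabla=\nabla$ and $\nu e=\nu$;
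\item for $a\in F_\ell$, the maps $a\nabla-\nabla a$ and $ae-ea$ take values in $F_{\ell+2c}\otimes U$;
\item $\nabla(F_h)\subseteq F_{h-n+2c}\otimes U$ for every $h$.
\end{enumerate}
\end{lem}

\begin{proof}
The operators $\xi_i=a_iP-Pa_i$ map $A$ into $U$ and vanish on $F_{n-1}$. Put
\[
\nabla_0(b)=\sum_i(1\otimes\xi_i)\partial_i(b),\qquad\nabla=\nabla_0(1-P),\qquad\nu=(1-P)\mu.
\]
Apply \eqref{chain} to the derivation $b\mapsto bP-Pb$, which has values in $\End_\K(A)$, and evaluate at $1$. This gives $\mu\nabla_0=1-P$, and (1) follows.

In \eqref{degree}, only the terms with $q+c\ge n$ survive $1\otimes\xi_i$. Thus $\nabla_0(F_h)\subseteq F_{h-n+2c}\otimes U$. As $1-P$ preserves every $F_h$, we obtain (3). We also see that $\nabla_0P$ takes values in $F_{2c}\otimes U$.

For $a\in F_\ell$ and $b\in A$, the Leibniz rule gives
\[
\nabla_0(ab)-a\nabla_0(b)=\sum_i(1\otimes\xi_i)\big(\partial_i(a)b\big)\in F_{\ell+c}\otimes U.
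\]
This proves (2) for $\nabla=\nabla_0-\nabla_0P$. It then holds for $e=\nabla\mu$, because $\mu$ is left $A$-linear.
\end{proof}

The complementary summand is removed by Pe\l czy\'nski's decomposition method \cite{Pelczynski}. This is where the isomorphism $L\cong L\oplus L$ is needed.

\begin{thm}\label{exist}
For every $N\ge0$ there is a homomorphism $A\to L$ which is injective on $F_N$.
\end{thm}

\begin{proof}
Fix a linear projection $Q$ of $A$ onto $F_{\ell+2c}$. The subspace
\[
T=\{b\in A\mid Q(F_\ell\, b)=0\}
\]
has finite codimension. Choose $n>N+2c$ with $F_n+T=A$, and a projection $P$ onto $F_n$ with $\ker P\subseteq T$. Let $U,\nabla,\nu,e$ be as in Lemma \ref{tail}, and consider the $A$-$L$-bimodules
\[
X=A\otimes U\otimes L,\qquad Y=(A\otimes L)\oplus X.
\]
In the formulas below, elements of $L$ act by left multiplication on the last tensor factor, and $Q$ acts on the first tensor factor of $X$. All maps are right $L$-linear.

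\smallskip
\emph{Step 1: two maps from $X$ to $Y$.} Define $\pi\colon Y\to X$ and $\eta\colon X\to Y$ by
\[
\pi=\begin{pmatrix}\nabla\otimes x_1&\ e\otimes x_2+(1-e)\otimes1\end{pmatrix},\qquad
\eta=\begin{pmatrix}\nu\otimes x_1^*\\ e\otimes x_2^*+(1-e)\otimes1\end{pmatrix}.
\]
Lemma \ref{tail}(1) and the relations of $L$ give
\[
\pi\eta=e\otimes(x_1x_1^*+x_2x_2^*)+(1-e)\otimes1=1,\qquad
\eta\pi=\begin{pmatrix}(1-P)\otimes1&0\\0&1\end{pmatrix}.
\]
In particular $\ker\pi=F_n\otimes L$, inside the first summand of $Y$.

Since $L\cong(U\otimes L)\oplus L$, there are $L$-linear maps $\theta\colon U\otimes L\to L$ and $\theta'\colon L\to U\otimes L$ with $\theta'\theta=1$ and $\ker\theta'\neq0$. Then
\[
\iota=\begin{pmatrix}1\otimes\theta\\0\end{pmatrix}\colon X\to Y,\qquad
\iota'=\begin{pmatrix}1\otimes\theta'&0\end{pmatrix}\colon Y\to X
\]
are bimodule maps, and $\iota'\iota=1$. By Lemma \ref{tail}(3), both $\pi\iota$ and $(1-Q)\pi\iota$ map $F_h\otimes U\otimes L$ into $F_{h-1}\otimes U\otimes L$ for every $h$. They are therefore locally nilpotent, so that $1+\pi\iota$ and $1+(1-Q)\pi\iota$ are automorphisms of the $L$-module $X$.

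\smallskip
\emph{Step 2: $X$ is a compression of $Y$ on $F_\ell$.} Put
\[
f=\eta+\iota,\qquad g_0=Q\iota'+(1-Q)\pi,\qquad g=\big(1+(1-Q)\pi\iota\big)^{-1}g_0.
\]
Let $a\in F_\ell$. Since $P\nu=0$, the map $\iota'\eta$ takes values in $T\otimes U\otimes L$. Hence $Q\iota'a\eta=Qa\iota'\eta=0$. By Lemma \ref{tail}(2) we have $(1-Q)\pi a=(1-Q)a\pi$. It follows that
\[
g_0a\eta=(1-Q)a\pi\eta=(1-Q)a,\qquad g_0a\iota=g_0\iota a=\big(Q+(1-Q)\pi\iota\big)a.
\]
Adding these equalities, we obtain $gaf=a$.

\smallskip
\emph{Step 3: the quotient.} Proposition \ref{key} provides a new action $\rho'$ of $A$ on $Y$, for which $f(X)$ is a sub-bimodule. Since $\pi f=1+\pi\iota$ is bijective,
\[
Y=(F_n\otimes L)\oplus f(X)
\]
as right $L$-modules. Thus $\rho'$ induces a homomorphism
\[
A\longrightarrow\End_L\big(Y/f(X)\big)\cong\M_{\dim F_n}(L)\cong L.
\]
Take $0\ne y\in\ker\theta'$. Both $\iota'$ and $\pi$ vanish on $F_n\otimes y$, and hence so does $g$. By the last assertion of Proposition \ref{key}, $\rho'(a_j)(b\otimes y)=a_jb\otimes y$ for $b\in F_{n-c}$. Therefore $\rho'(a)(1\otimes y)=a\otimes y$ for $a\in F_N$. If $a\neq0$, this is a nonzero element of $F_n\otimes L$, so it is not in $f(X)$.
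\end{proof}

\section{Embeddings with a conditional expectation}

In this section we characterize the finitely generated quasi-free algebras as the finitely generated ranges of conditional expectations on $L$ (Theorem \ref{main}). We treat free algebras by hand, and reduce the general case to that one.

\begin{defn}
A \emph{conditional expectation} for a homomorphism $\phi\colon A\to C$ is a linear map $\E\colon C\to A$ such that $\E(1)=1$ and $\E(\phi(a)y\phi(b))=a\E(y)b$ for all $a,b\in A$ and $y\in C$.
\end{defn}

Note that $\E\phi$ is then the identity of $A$, so $\phi$ is injective. The next lemma uses Voiculescu's semicircular elements \cite{VDN}.

\begin{lem}\label{free}
The free algebra $R=\K\langle z_1,\dots,z_s\rangle$ has an embedding into $L$ with a conditional expectation.
\end{lem}

\begin{proof}
A free algebra is an algebra retract of any free algebra of larger rank, so we may assume that $s=2^q-1$ with $q\ge1$. Let $L'$ be the sum of the homogeneous components of $L$ whose degree, in the standard grading, is divisible by $q$. The other components form an $L'$-bimodule complement to $L'$. Let $y_0,\dots,y_s$ be the words of length $q$ in $x_1,x_2$. These elements and their adjoints generate $L'$ and satisfy the relations of the simple algebra $L_\K(1,s+1)$. So $L'\cong L_\K(1,s+1)$. By \cite[Section 1.5]{lpabook}, a basis of $L'$ is given by those monomials
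\[
[w;p]=y_{i_1}\cdots y_{i_p}\,y_{i_{p+1}}^*\cdots y_{i_n}^*\qquad(w=i_1\cdots i_n,\ 0\le p\le n)
\]
which have no factor $y_0y_0^*$. Those in which the letter $0$ does not occur span the subalgebra $S$ generated by the $y_i$ and $y_i^*$ with $i\ne0$. Multiplying any other basis monomial on either side by one of these generators gives zero or a basis monomial containing the letter $0$. Hence $S$ has an $S$-bimodule complement in $L'$.

Put $z_i=y_i+y_i^*$ for $1\le i\le s$. Let $w=i_1\cdots i_n$ be a word in nonzero letters, and let $1\le h\le n$. Modulo shorter monomials of $S$,
\[
z_{i_1}\cdots z_{i_n}\equiv\sum_{p=0}^{n}[w;p],\qquad
z_{i_1}\cdots z_{i_{h-1}}\,y_{i_h}^*\,z_{i_{h+1}}\cdots z_{i_n}\equiv\sum_{p=0}^{h-1}[w;p].
\]
By triangularity, the left-hand sides form a basis of $S$ as $w$ and $h$ vary. So the $z_i$ generate a copy of $R$, and $S=R\oplus\sum_{i\ge1} Ry_i^*R$. Altogether, $R$ has an $R$-bimodule complement in $L$.
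\end{proof}

Let $L$ act on the vector space with basis $e_0,e_1,\dots$ by $x_1e_n=e_{2n}$ and $x_2e_n=e_{2n+1}$, with $x_i^*$ acting as the transpose of $x_i$. As $L$ is simple, this identifies $L$ with an algebra of row- and column-finite $\mathbb N\times\mathbb N$ matrices over $\K$ which contains no nonzero finitely supported matrix. Let $\M_\infty(R)$ denote the finitely supported matrices over $R$. Then
\[
W=L\oplus\M_\infty(R)
\]
is an algebra of row- and column-finite matrices over $R$.

\begin{lem}\label{wreath}
There are a homomorphism $\psi\colon W\to L$ and a linear map $\Theta$, from $L$ to the space of all $\mathbb N\times\mathbb N$ matrices over $R$, such that $\Theta(1)=1$ and
\[
\Theta\big(\psi(w)\,y\,\psi(w')\big)=w\,\Theta(y)\,w'\qquad(w,w'\in W,\ y\in L).
\]
\end{lem}

\begin{proof}
Using Lemma \ref{free}, regard $R$ as a subalgebra of $L$ with a conditional expectation $\E_R$. The formulas
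\[
\alpha(x_1)=x_1x_1^*+x_2x_1x_2^*,\qquad\alpha(x_2)=x_2^2,\qquad\alpha(x_i^*)=\alpha(x_i)^*
\]
define an endomorphism of $L$, and $\alpha(x_1)x_1=x_1$. So we can define $t_n\in L$ by $t_0=x_1$, $t_{2n}=\alpha(x_1)t_n$ and $t_{2n+1}=\alpha(x_2)t_n$. Induction on $p+n$ shows that $t_p^*t_n=\delta_{pn}$. Put
\[
\psi(y+w)=\alpha(y)+\sum_{p,n}t_pw_{pn}t_n^*\qquad(y\in L,\ w\in\M_\infty(R)).
\]
For every $w\in W$ we have
\[
\psi(w)t_n=\sum_pt_pw_{pn},\qquad t_p^*\psi(w)=\sum_nw_{pn}t_n^*.
\]
Indeed, this is clear for $w\in\M_\infty(R)$, and for $w\in L$ it suffices to check it on the four generators. These identities show that $\psi$ is multiplicative, and that $\Theta(y)=\big(\E_R(t_p^*yt_n)\big)_{p,n}$ has the required properties.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{main}
Let $\K$ be a field and $A$ a nonzero finitely generated $\K$-algebra. The following are equivalent:
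\begin{enumerate}[\upshape(1)]
\item $A$ is quasi-free;
\item there is an embedding $A\to L_\K(1,2)$ with a conditional expectation.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Longrightarrow(2)$. We use the notation of Section 2, so $A=R/I$. A bar denotes entrywise reduction modulo $I$. By Theorem \ref{exist}, there is a homomorphism $\rho_0\colon A\to L\subseteq W$ which is injective on $F_\ell$. We write $\rho\colon A\to\M_r(W)$ for the direct sum of $r$ copies of $\rho_0$, where $r$ will be increased as needed. Each $\rho(a)$ is an infinite matrix with entries in $\K$. The rows and columns by which we multiply it are always finitely supported.

\smallskip
\emph{Claim.} Let $J$ be an ideal of $R$, and let $\tau_{ij}\colon F_\ell\to J^2$, $0\le i,j\le p$, be linear maps. For some $r$, there are rows $v_i$ and columns $u_j$ with entries in $J$ such that $v_i\rho(a)u_j=\tau_{ij}(a)$ for all $a\in F_\ell$ and all $i,j$.

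Indeed, the families $(\tau_{ij})$ which arise in this way are closed under addition, as one sees by using separate copies of $\rho_0$. They include each family with a single nonzero member of the form $a\mapsto\rho_0(a)_{nn'}\,bb'$, where $b,b'\in J$. Since $\rho_0$ is injective on $F_\ell$, the matrix coefficients $a\mapsto\rho_0(a)_{nn'}$ span the dual of $F_\ell$. This proves the claim.

\smallskip
As $A$ is quasi-free, the map $R/I^2\to A$ has a multiplicative section. Lift it to a linear map $\sigma\colon A\to R$. Then $\overline{\sigma(a)}=a$ and $\sigma(ab)-\sigma(a)\sigma(b)\in I^2$. By the claim for $J=R$, there are columns $u,u'$ and rows $v,v'$ with
\begin{equation}\label{gram}
v\rho(a)u=v'\rho(a)u=v\rho(a)u'=\sigma(a),\qquad v'\rho(a)u'=0\qquad(a\in F_\ell).
\end{equation}
For $1\le i\le s$, put
\[
\kappa_0=u',\quad\kappa_i=\rho(a_i)u-u\sigma(a_i),\qquad\lambda_0=v',\quad\lambda_i=v\rho(a_i)-\sigma(a_i)v.
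\]
For $a\in F_{4c}$ and $i,j\ge1$, equations \eqref{gram} give $\lambda_0\rho(a)\kappa_0=0$ and
\begin{align*}
\lambda_0\rho(a)\kappa_j&=\sigma(aa_j)-\sigma(a)\sigma(a_j),\\
\lambda_i\rho(a)\kappa_0&=\sigma(a_ia)-\sigma(a_i)\sigma(a),\\
\lambda_i\rho(a)\kappa_j&=\sigma(a_iaa_j)-\sigma(a_ia)\sigma(a_j)-\sigma(a_i)\big(\sigma(aa_j)-\sigma(a)\sigma(a_j)\big).
\end{align*}
All these elements lie in $I^2$, so we can cancel them by the claim for $J=I$. That is, we add further copies of $\rho_0$ and extend the $\kappa_j$ and $\lambda_i$ by entries from $I$, in such a way that
\[
\lambda_i\,\rho(F_{4c})\,\kappa_j=0\qquad(0\le i,j\le s).
\]
We extend $u,u',v,v'$ by zeros. Then \eqref{gram} still holds, and the formulas defining $\kappa_i$ and $\lambda_i$ still hold modulo $I$.

For $1\le i\le s$, consider the finitely supported matrix $\xi_i=\kappa_i\lambda_0+\kappa_0\lambda_i$. We have $\xi_i\rho(F_{4c})\xi_j=0$. By Lemma \ref{perturb}, there is a homomorphism
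\[
\rho'\colon A\longrightarrow\M_r(W),\qquad\rho'(a_j)=\rho(a_j)-D_\xi(a_j).
\]
We show that
\begin{equation}\label{summand}
\overline{\rho'(a)}\,\bar u=\bar u\,a,\qquad\bar v\,\overline{\rho'(a)}=a\,\bar v,\qquad\bar v\bar u=1\qquad(a\in A).
\end{equation}
The last equality is part of \eqref{gram}. Columns over $A$ form an $A$-bimodule, with left action through $\rho$. Rows over $A$ form an $A$-bimodule, with right action through $\rho$. The maps $\kappa(a)=\rho(a)\bar u-\bar ua$ and $\lambda(a)=\bar v\rho(a)-a\bar v$ are derivations into these bimodules, with $\kappa(a_i)=\bar\kappa_i$ and $\lambda(a_i)=\bar\lambda_i$. For $b\in F_c$ and $i\ge1$, equations \eqref{gram} give
\[
\bar\lambda_0\rho(b)\bar u=b=\bar v\rho(b)\bar\kappa_0,\qquad\bar\lambda_i\rho(b)\bar u=0=\bar v\rho(b)\bar\kappa_i.
\]
Hence $\bar\xi_i\rho(b)\bar u=\kappa(a_i)b$ and $\bar v\rho(b)\bar\xi_i=b\lambda(a_i)$. By \eqref{chain}, we get $\overline{D_\xi(a_j)}\,\bar u=\kappa(a_j)$ and $\bar v\,\overline{D_\xi(a_j)}=\lambda(a_j)$. This is \eqref{summand} for the generators, and the general case follows.

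Finally, apply the maps of Lemma \ref{wreath} entrywise to $r\times r$ matrices, and put
\[
\phi=\psi\rho'\colon A\to\M_r(L),\qquad\E(y)=\bar v\,\overline{\Theta(y)}\,\bar u\quad(y\in\M_r(L)).
\]
By \eqref{summand} we have $\E(1)=1$ and
\[
\E\big(\phi(a)y\phi(b)\big)=\bar v\,\overline{\rho'(a)}\;\overline{\Theta(y)}\;\overline{\rho'(b)}\,\bar u=a\E(y)b.
\]
Since $\M_r(L)\cong L$, this proves (2).

\medskip
$(2)\Longrightarrow(1)$. We regard $A$ as a subalgebra of $L$, with conditional expectation $\E$. First we show that $A$ is semihereditary. Let $b$ be a row of length $n$ over $A$. Since $L$ is hereditary, the surjection $L^n\to bL^n$ splits. So there is $e\in\M_n(L)$ such that $be=b$, and $ey=0$ for every column $y$ with $by=0$. Then $b\E(e)=b$, and $\E(e)y=0$ for every $y\in A^n$ with $by=0$. Thus $\E(e)$ induces a section of $A^n\to bA^n$, and the right ideal $bA^n$ is projective. The same argument applies on the left. Consequently, finitely generated submodules of free left or right $A$-modules are projective.

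Apply Lemma \ref{fox} to the quasi-free algebra $L$ and its four generators, which we call $y_1,\dots,y_4$. We obtain derivations $\partial_i\colon L\to L\otimes L$. Since $A$ is finitely generated, there are a finitely generated left $A$-submodule $M'$ and a finitely generated right $A$-submodule $M$ of $L$ with $\partial_i(A)\subseteq M'\otimes M$ for all $i$. Put
\[
N'=A+M'+\sum_iM'y_i,\qquad N=A+M+\sum_iy_iM.
\]
Let $b_1,\dots,b_n$ generate the left module $N'$. The map $N\to A^n$, $y\mapsto(\E(b_jy))_j$, has finitely generated projective image. By lifting a dual basis, we find finitely many $n_h\in N$ and $\eta_h\in\Hom_A(N,A)$ such that $\E(by)=\sum_h\E(bn_h)\eta_h(y)$ for all $b\in N'$ and $y\in N$. Thus
\[
\beta\colon N'\otimes N\longrightarrow A\otimes A,\qquad\beta(b\otimes y)=\sum_h\E(bn_h)\otimes\eta_h(y),
\]
is a bimodule map with $\mu\beta(b\otimes y)=\E(by)$. It follows that
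\[
\gamma_i(b\otimes y)=\beta(by_i\otimes y-b\otimes y_iy)
\]
defines a bimodule map $\gamma_i\colon M'\otimes M\to\Omega_A$, and that $\omega=\beta(1\otimes1)-1\otimes1$ lies in $\Omega_A$. By \eqref{chain} for the universal derivation of $L$,
\begin{equation}\label{factor}
\sum_i\gamma_i\partial_i(a)=\beta(a\otimes1-1\otimes a)=\dd a+(\dd a)\#\omega\qquad(a\in A).
\end{equation}

Each $\gamma_i$ is a finite sum of maps $\zeta'\otimes\zeta$ with $\zeta'\in\Hom_A(M',A)$ and $\zeta\in\Hom_A(M,A)$. Let $P'$ and $P$ be the quotients of $M'$ and $M$ by the common kernels of the finitely many $\zeta'$ and $\zeta$ which occur. They are finitely generated submodules of free modules, and hence projective. Every $\gamma_i$ factors through the surjection $M'\otimes M\to P'\otimes P$. So \eqref{factor} expresses $\dd$ as the composite of a derivation into the projective bimodule $(P'\otimes P)^4\oplus(A\otimes A)$ with a bimodule map to $\Omega_A$. By the universal property of $\dd$, the identity of $\Omega_A$ factors through this bimodule. Therefore $\Omega_A$ is projective.
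\end{proof}

As a consequence, we obtain the counterpart of the fact that the separable $C^*$-algebras which embed into $\mathcal O_2$ are the subalgebras of nuclear ones.

\begin{cor}\label{subalgebras}
A nonzero algebra embeds into $L_\K(1,2)$ if and only if it embeds into some finitely generated quasi-free algebra. In particular, every nonzero finitely generated algebra in Example \ref{examples} embeds into $L_\K(1,2)$, and so does the free product of any two subalgebras of $L_\K(1,2)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{main}, noting that $L$ and $L*_\K L$ are finitely generated and quasi-free.
\end{proof}

\begin{cor}\label{consequences}
Let $A$ be a nonzero finitely generated quasi-free $\K$-algebra.
\begin{enumerate}[\upshape(1)]
\item If $\K$ is computable, then $A$ has solvable word problem.
\item If $\K=\mathbb C$, then $A$ is isomorphic to a subalgebra of $\mathcal O_2$.
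\end{enumerate}
\end{cor}

\begin{proof}
Fix the images of the generators under an embedding $A\to L$. A polynomial in these images can be reduced effectively to the monomial basis of $L$, which gives (1). For (2), use the inclusion $L_{\mathbb C}(1,2)\subseteq\mathcal O_2$.
\end{proof}

\section{Uniqueness of embeddings up to homotopy}

In this last section we classify the embeddings of a finitely generated quasi-free algebra, first into $L$ (Theorem \ref{unique}) and then into any central purely infinite simple algebra (Theorem \ref{group}).

Recall that a nonzero algebra $B$ is \emph{purely infinite simple} if it is not a division ring and for each $0\ne y\in B$ there are $p,q\in B$ with $pyq=1$. Every finitely generated projective $B$-module is then isomorphic to a direct summand of $B$ \cite[Proposition 1.5 and Theorem 1.6]{AGP}. We call $B$ \emph{central} if its centre is $\K$. The following lemma is modelled on the approximation of nuclear maps by compressions in \cite[Section 1]{KP}.

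\begin{lem}\label{onestep}
Let $B$ be central and purely infinite simple, $V\subseteq B$ a finite-dimensional subspace, and $\tau\colon V\to B$ a linear map. There are $p,q\in B$ with $pyq=\tau(y)$ for all $y\in V$.
\end{lem}

\begin{proof}
We first show that for each $y\in B$ there are $p,q$ with $pq=1$ and $pyq\in\K$. Suppose that $(1-e)ye\ne0$ for some idempotent $e$. Choose $p_1\in B(1-e)$ and $q\in eB$ with $p_1yq=1$. Since $p_1q=0$, the element $p=p_1y-(p_1y^2q)p_1$ satisfies $pq=1$ and $pyq=0$. If there is no such $e$, then $y$ commutes with all idempotents. Fix an idempotent $e\ne0,1$. The elements of $e+eB(1-e)$ and $e+(1-e)Be$ are idempotents, and they generate $B$ by simplicity. So in this case $y\in\K$, and we take $p=q=1$.

By iteration, for any finite-dimensional $V'\subseteq B$ there are $p,q$ with $pq=1$ and $pV'q\subseteq\K$. Given $0\neq y\in V$, choose $p',q'$ with $p'yq'=1$ and apply this to $V'=p'Vq'$. We see that the $\K$-valued maps on $V$ of the form $y\mapsto pyq$ separate the points of $V$. So the dual of $V$ has a basis of the form $\omega_i(y)=p_iyq_i$, $1\le i\le n$. After compressing $\sum_{i,j}p_iVq_j$ in the same way, we may assume that $p_iVq_j\subseteq\K$ for all $i,j$. Since $B^n$ is a direct summand of $B$, there are $u_i,v_i\in B$ with $v_iu_j=\delta_{ij}$. Write $\tau(y)=\sum_i\omega_i(y)b_i$. Then $p=\sum_ib_iv_ip_i$ and $q=\sum_jq_ju_j$ are as required.
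\end{proof}

Let $\mathcal R(A,B)$ be the class of $A$-$B$-bimodules which are finitely generated and projective over $B$. We call such a bimodule \emph{faithful} if it is faithful over $A$.

\begin{prop}\label{absorb}
Let $A$ be nonzero, finitely generated and quasi-free, and let $B$ be central and purely infinite simple. Let $X,Y\in\mathcal R(A,B)$, with $Y$ faithful. Then the action $A\to\End_B(Y)$ is polynomially homotopic to an action for which $X$ is isomorphic to a bimodule direct summand of $Y$.
\end{prop}

\begin{proof}
We may take $Y=eB$ and $X=e'B$ for idempotents $e,e'\in B$. The actions are then homomorphisms $\rho\colon A\to eBe$ and $\sigma\colon A\to e'Be'$, with $\rho$ injective. Lemma \ref{onestep} gives $p,q\in B$ with $p\rho(a)q=\sigma(a)$ for $a\in F_\ell$. So Proposition \ref{key} applies to the left multiplications $f$ by $eqe'$ and $g$ by $e'pe$. With respect to the decomposition $Y=f(X)\oplus\ker g$ of $B$-modules, the resulting action has the form $\left(\begin{smallmatrix}\sigma&D\\0&\sigma'\end{smallmatrix}\right)$. The homomorphism $\left(\begin{smallmatrix}\sigma&tD\\0&\sigma'\end{smallmatrix}\right)$ joins it to $\sigma\oplus\sigma'$.
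\end{proof}

\begin{thm}\label{unique}
Any two embeddings of a finitely generated quasi-free algebra $A$ into $L_\K(1,2)$ are polynomially homotopic.
\end{thm}

\begin{proof}
For homomorphisms $\phi,\psi\colon A\to L$, put $(\phi\oplus\psi)(a)=x_1\phi(a)x_1^*+x_2\psi(a)x_2^*$. This operation respects homotopy, and it is associative and commutative up to conjugation by units. By \cite[Theorem 1.3]{CM}, all unital endomorphisms of $L$ are polynomially homotopic. Applying this to inner automorphisms and to $y\mapsto x_1yx_1^*+x_2yx_2^*$, we see that conjugate homomorphisms are homotopic, and that $\psi\oplus\psi\simeq\psi$.

Now let $\phi$ and $\psi$ be embeddings. Apply Proposition \ref{absorb} with $Y$ given by $\phi$ and $X$ given by $\psi\oplus\psi$. The complement of the first copy of $\psi$ is a nonzero finitely generated projective $L$-module, so it is isomorphic to $L$. Hence $\phi\simeq\psi\oplus\chi$ for some homomorphism $\chi\colon A\to L$. It follows that
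\[
\psi\oplus\phi\simeq\psi\oplus\psi\oplus\chi\simeq\psi\oplus\chi\simeq\phi.
\]
By symmetry $\phi\oplus\psi\simeq\psi$, and so $\phi\simeq\psi$.
\end{proof}

For other targets the answer is a group. Let \emph{homotopy} be the equivalence relation on $\mathcal R(A,B)$ generated by isomorphism and by relating $M/Mt$ to $M/M(t-1)$ for $M\in\mathcal R(A,B[t])$. The homotopy classes form a commutative monoid $\mathcal V(A,B)$ under direct sum. Its group completion $K^h(A,B)$ is the homotopy invariant version of Kassel's bivariant Grothendieck group \cite{Kassel}. Under the tensor product of bimodules, these groups are the morphism groups of a category whose objects are the algebras. If $B$ is purely infinite simple, every faithful bimodule comes from an embedding of $A$ into a corner of $B$. So the next theorem says that each class is realized by such an embedding, uniquely up to homotopy.

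\begin{thm}\label{group}
Let $A$ be nonzero, finitely generated and quasi-free, and let $B$ be central and purely infinite simple. The set $S\subseteq\mathcal V(A,B)$ of classes of faithful bimodules is a group, and the natural map $S\to K^h(A,B)$ is an isomorphism.
\end{thm}

\begin{proof}
Write $B\cong B^2\oplus P$ and put $H=B\oplus P$. Then $H\cong H\oplus H$, so $L$ embeds into $\End_B(H)$. By Theorem \ref{main}, $S$ is not empty. Clearly $S+\mathcal V(A,B)\subseteq S$. Let $x,y\in S$. By Proposition \ref{absorb} there is $z\in\mathcal V(A,B)$ with $y=(x+y)+z=x+(y+z)$, and $y+z\in S$. Thus $S$ is a nonempty commutative semigroup in which subtraction is always possible, that is, a group. Let $o$ be its neutral element. The map $x\mapsto x+o$ is a monoid homomorphism $\mathcal V(A,B)\to S$ which is the identity on $S$. Any homomorphism from $\mathcal V(A,B)$ to a group kills $o$, and so factors uniquely through this map. Hence $S$ is the group completion of $\mathcal V(A,B)$.
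\end{proof}

\begin{cor}\label{KPcor}
Let $A$ and $B$ be finitely generated quasi-free algebras which are central and purely infinite simple, and let $\xi\in K^h(A,B)$ be invertible. Then $\xi$ and $\xi^{-1}$ are represented by not necessarily unital embeddings $\phi\colon A\to B$ and $\psi\colon B\to A$, and the bimodules of $\psi\phi$ and $\phi\psi$ are homotopic to those of the identity maps.
\end{cor}

\begin{proof}
The surjectivity in Theorem \ref{group} provides $\phi$ and $\psi$. The composites are injective and have the same classes in $K^h$ as the identity maps, so the injectivity in Theorem \ref{group} applies.
\end{proof}

When $A$ is a simple Leavitt path algebra of a finite graph and $B$ is $K_1$-regular and purely infinite simple, Corti\~nas and Montero \cite[Theorem 1.8]{CM} identify the $\M_2$-homotopy classes of nonzero homomorphisms $A\to B$ with the group $kk(A,B)$ of Corti\~nas and Thom \cite{CT}. Theorem \ref{group} needs no graph, but we have not compared its invariant with $kk$.

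\begin{quess}
Is $K^h(A,B)\cong kk(A,B)$ for all finitely generated quasi-free algebras $A$ and $B$?
\end{quess}

\end{document}
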